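# The size of the singular set in optimal transport and generated Jacobian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Without the Ma–Trudinger–Wang condition, optimal maps for general costs, and solutions of generated Jacobian equations, were known to be regular only outside a closed set of measure zero. We prove that for a generating function of class $C^s$, $2<s\le4$, this singular set has dimension at most $n-1+\frac1{s-1}$, and that the bound is attained for every such $s$. On every closed Riemannian manifold, the optimal map between smooth positive densities is smooth outside a closed set of dimension at most $n-\frac23$. The bound $n-1$, recently proved for the quadratic cost, fails for $C^k$ costs for every finite $k$. For $C^\infty$ costs the singular set need not be rectifiable.

## 1. Introduction

### Setting

Let $n\ge2$ and let $\Omega,\Omega^*\subset\mathbb R^n$ be bounded open sets. Let $f,g$ be probability densities on them, positive and Hölder continuous up to the boundary. Let $I$ be a compact interval. Let $G(x,y,z)$ be of class $C^s$, $s>2$, near $\overline\Omega\times\overline{\Omega^*}\times I$, with $G_z<0$. For non-integer $s$, $C^s$ denotes the Hölder class.

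A *weak solution* consists of functions $u\in C(\overline\Omega)$ and $v\in C(\overline{\Omega^*};I)$ with
$$D(x,y):=u(x)-G(x,y,v(y))\ge0,$$
together with a measure $\gamma$ on $\Gamma=\{D=0\}$ whose marginals are $f\,dx$ and $g\,dy$. If $(x,y)\in\Gamma$, we call $(x,y)$ a *contact pair*, and we call $x$ and $y$ *partners*. Every point has a partner, because the support of $\gamma$ is compact.

We impose Trudinger's nondegeneracy conditions [T], and only at contact pairs. Derivatives are evaluated at $(x,y,v(y))$.

- **(G1)** Distinct partners $y$ of a point $x$ give distinct values of $G_x$.
- **(G1\*)** Distinct partners $x$ of a point $y$ give distinct values of $G_y/G_z$.
- **(G2)** The matrix $E=G_{xy}-G_z^{-1}G_{xz}\otimes G_y$ is invertible.

For optimal transport with a bi-twisted nondegenerate cost $c$, take $G=-c(x,y)-z$; Kantorovich duality provides $(u,v,\gamma)$. The definition also covers the generalized solutions of [T, §4], with $v$ the $G$-transform of $u$, when they stay in a compact part of the admissible range. These arise in near-field optics.

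A point of $\Omega$ is *regular* if it has a neighbourhood $W$ such that:

- $u\in C^{2,\beta}(W)$ for some $\beta>0$;
- each $x\in W$ has exactly one partner $T(x)$, and $T(x)$ has no other partner;
- $T$ is a $C^1$ diffeomorphism of $W$ onto an open subset of $\Omega^*$.

On $W$, the function $u$ is an elliptic solution of the generated Jacobian equation
$$\det(D^2u-G_{xx})=|\det E|\,\frac{f}{g\circ T}.$$
So if $G,f,g$ are smooth, Schauder theory makes $u$ and $T$ smooth there. The *singular set* $\Sigma$ is the relatively closed set of non-regular points of $\Omega$.

### Previous results

Full regularity holds under convexity conditions on the domains and the Ma–Trudinger–Wang (MTW) condition on $G$ [C2, MTW, FKM, T, GK]. The MTW condition is necessary for this [L], and it is restrictive. For example, it fails on any manifold that has a negative sectional curvature somewhere.

Without these conditions, $|\Sigma|=0$ was proved:

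- for the quadratic cost, by Figalli [F1] and Figalli–Kim [FK];
- for general costs and on Riemannian manifolds, by De Philippis–Figalli [DF2];
- for generated Jacobian equations, by Jhaveri [J].

See also [CF, GO, OPR]. The problem of a finer estimate for $\Sigma$ was raised in [DF1].

For the Euclidean quadratic cost and smooth domains, Chen, Li, Li, Liu and Wu [CLLLW] recently proved $\dim_{\mathcal H}\Sigma\le n-1$. Mooney [Mo] had earlier treated Alexandrov solutions. In the quadratic setting, $\Sigma$ is conjectured to have the structure of the singular set of a convex function; see [Go, §4]. For general costs, general Riemannian manifolds, or generated Jacobian equations, I know of no previous bound on the dimension of $\Sigma$ below $n$.

### New results

**Theorem 1.** *Let $2<s\le4$ and let $\Omega^*$ have Lipschitz boundary. If $s>3$, assume also that $\Omega^*$ satisfies a uniform exterior ball condition, as $C^{1,1}$ domains and convex domains do. Then for every weak solution and every compact $K\subset\Omega$ there is $C$ such that*
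$$\big|\{x\in K:\operatorname{dist}(x,\Sigma)<r\}\big|\le C\,r^{\frac{s-2}{s-1}}\qquad(r>0).$$
*In particular, $\Sigma$ has locally finite Hausdorff measure of dimension $n-1+\frac1{s-1}$.*

For smooth data this gives $\dim_{\mathcal H}\Sigma\le n-\frac23$. No MTW condition, monotonicity condition or domain convexity is assumed.

**Theorem 2.** *Let $M$ be a closed connected smooth Riemannian $n$-manifold, and let $f,g$ be positive Hölder continuous probability densities. The singular set of the optimal map for the cost $d^2/2$ has $\sigma$-finite $\mathcal H^{n-2/3}$ measure. If $f$ and $g$ are smooth, the map is therefore smooth outside a closed set of dimension at most $n-\frac23$.*

**Theorem 3.** *Let $2<s\le\infty$. There is $\Theta\in C^s_c((0,1)^2)$ such that the cost*
$$c(x,y)=\tfrac12|x-y|^2-\Theta(x_1,y_2)$$
*is bi-twisted, satisfies $|\det c_{xy}|=1$, and has the following property. Let $T$ be the optimal map from Lebesgue measure on $(0,1)^n$ to itself. Let $\Sigma_0\subset\Sigma$ be the set of points near which $T$ has no continuous representative.*

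1. *If $s<\infty$, then $\dim_{\mathcal H}\Sigma_0\ge n-1+\frac1{s-1}$.*
2. *If $s=\infty$, then $\Sigma_0$ does not have $\sigma$-finite $\mathcal H^{n-1}$ measure. In particular, it is not countably $(n-1)$-rectifiable.*

Thus Theorem 1 is sharp for every $n\ge2$ and every $s\in(2,4]$, even if one asks only for continuity of the map. For $s>4$ the optimal dimension lies between $n-1+\frac1{s-1}$ and $n-\frac23$, and we do not determine it. In particular, we leave open whether the dimension is at most $n-1$ for $C^\infty$ data.

### The idea

Take $s=4$. In the exponential coordinates familiar from [LTW, FKM], the cost differs from a bilinear one by $O(|X|^2|Y|^2)$. Suppose that at a contact pair both $u$ and $v$ are touched from above by paraboloids of opening $\Lambda$. Their sections of height $h$ then have diameter $O(\sqrt{\Lambda h})$. So the cost is almost bilinear on them once $h\ll\Lambda^{-2}$, however eccentric they are.

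We show that this forces regularity in a ball of radius $c\Lambda^{-3/2}$. The paraboloids exist outside a set of mass $O(1/\Lambda)$, which gives the exponent $2/3$.

Two difficulties arise. First, the solution is not known to be close to a quadratic at the starting scale. Second, without the MTW condition, points of a section may exchange mass with distant points, and a section may reach $\partial\Omega^*$. In Section 4 we encode these effects in an exact pair of Legendre transforms, and show that they are absent from a smaller section.

The iteration in Section 5 follows Caffarelli's perturbation scheme [C1], as does [DF2]. The combination of a regularity criterion with a measure estimate for touching paraboloids is in the spirit of Armstrong–Silvestre–Smart [ASS].

From Monge–Ampère theory we use only the following classical facts [F2, Chapters 2–3]. If $S$ is a convex body with $B_c\subset S\subset B_C$, there is a convex Alexandrov solution of $\det D^2w=1$ in $S$ with $w=0$ on $\partial S$. It satisfies
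$$\|w\|_{C^{1/n}(S)}\le C',\qquad\text{and}\qquad \tfrac1{C'}\mathrm{Id}\le D^2w\le C'\,\mathrm{Id},\quad|D^3w|\le C'\quad\text{in }B_{c/2},\tag{1.1}$$
where $C'=C'(n,c,C)$.

## 2. Approximate solutions of the Monge–Ampère equation

Let $\varphi,\psi$ be lower semicontinuous convex functions that are Legendre transforms of each other. Write
$$\partial_\varepsilon\varphi(A)=\{Y:\ \varphi(X)+\psi(Y)-X\cdot Y\le\varepsilon\text{ for some }X\in A\},$$
and define $\partial_\varepsilon\psi$ symmetrically. In this section all constants depend only on $n$.

**Lemma 2.1.** *There are $a\in(0,1]$ and $\varepsilon_0,c,C>0$ with the following property. Let $\varphi,\psi:\mathbb R^n\to[0,\infty]$ be as above, with $\varphi(0)=\psi(0)=0$ and bounded sublevel sets. Put*
$$\mathcal A=\{X:\varphi((1+a)X)\le\tfrac12\},\qquad\mathcal A^*=\{Y:\psi((1+a)Y)\le\tfrac12\}.$$
*Suppose that $0<\varepsilon\le\varepsilon_0$ and that*
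$$|A|\le(1+\varepsilon)|\partial_\varepsilon\varphi(A)|,\qquad|F|\le(1+\varepsilon)|\partial_\varepsilon\psi(F)|\tag{2.1}$$
*for all compact $A\subset\mathcal A$ and $F\subset\mathcal A^*$. Then there is a positive definite quadratic form $Q$ such that $\{Q\le c\}\subset\mathcal A$ and*
$$|\varphi-Q|\le C(\varepsilon^{1/4}+Q^{3/2})\quad\text{on }\{Q\le c\}.$$

*Proof.* Replace $\varphi(X)$ by $2L\varphi(X/\sqrt{2L})$, and likewise $\psi$. This changes the level $\frac12$ in the definitions of $\mathcal A,\mathcal A^*$ to $L$, and multiplies $\varepsilon$ by $2L$. The constants in Step 1 are independent of $a\le1$ and of $L$. We fix $a$ and $L$ at the end of that step.

**Step 1: normalization.** Let $S=\{\varphi\le1\}$ and $S'=\{\varphi\le\frac12\}$. Since $\psi$ has bounded sublevel sets, $\varphi$ is finite near $0$, so $S$ is a convex body. Make a volume-preserving linear change of $X$ and the dual change of $Y$. By John's lemma we may then assume
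$$\overline B_r(\xi)\subset S\subset\overline B_{nr}(\xi).$$

The ball $A=\overline B_{r/4}(\xi/2)$ and its $r/4$-neighbourhood lie in $S/2\subset\mathcal A\cap S$. Hence $\partial_\varepsilon\varphi(A)\subset\overline B_{8/r}$, and (2.1) gives $r\le C$.

Fix $X_0\in S'$ and put $d=\operatorname{dist}(X_0,\partial S)$. For $R\ge1$ let
$$P=\{Y:\ |Y|\le R/r,\quad Y\cdot(X-X_0)\le\tfrac12\text{ for all }X\in S\}.$$
This convex set contains $B_{1/(4nr)}$ and a vector of length $\min\{R/r,1/(2d)\}$. So
$$|P|\ge cr^{-n}\min\{R,r/d\}.$$

For $Y\in P$ and $X\notin S$ we have
$$\varphi(X)-\varphi(X_0)\ge Y\cdot(X-X_0).\tag{2.2}$$
Indeed, if $\varphi(X)<\infty$, then $X_0+t(X-X_0)\in S$ for $t=\frac1{2(\varphi(X)-\varphi(X_0))}<1$.

It follows that $\psi(Y)\le\sup_{X\in S}X\cdot Y\le2nR$. Thus $P/2\subset\mathcal A^*$ if $L\ge2nR$.

Moreover $\partial_\varepsilon\psi(P/2)\subset S$. Otherwise some $X\notin S$ and $Y\in P$ satisfy
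$$\varphi(X)-\varphi(X_0)\le\tfrac12Y\cdot(X-X_0)+\varepsilon.$$
With (2.2) this gives $\varphi(X)\le\frac12+2\varepsilon<1$, a contradiction.

Now (2.1) yields $\min\{R,r/d\}\le Cr^{2n}$. Since $d\le nr$, we get $r\ge c$. Since $r\le C$, a large choice of $R=R(n)$ gives $d\ge c$.

Therefore $B_c\subset S/2\subset S'\subset B_C$. Also, $\varphi$ is $C$-Lipschitz on $S'$ and equals $\frac12$ on $\partial S'$, and $\psi\le C_1$ on $\partial\varphi(S')$ for some $C_1\ge1$.

The bounds on $d$ and $r$ give $(1+a)S'\subset S$ for a dimensional constant $a$, which we now fix. Take $L=4nRC_1$. The same argument, applied to $\psi(\sqrt t\,Y)/t$ with $t=2C_1$, gives $(1+a)\{\psi\le C_1\}\subset\{\psi\le2C_1\}$. Hence
$$\partial\varphi(S')\subset\mathcal A^*.\tag{2.3}$$

**Step 2: comparison.** Let $\det D^2w=1$ in $S'$ with $w=0$ on $\partial S'$. Put $\varphi_0=\varphi-\frac12$, $\tau=\varepsilon^{1/3}$ and $w_\pm=(1\pm\tau)w$. For $t>0$ the sets
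$$A_t=\{X\in S':\varphi_0-w_-\ge t\},\qquad F_t=\{X\in S':w_+-\varphi_0\ge t\}$$
are compact and lie in the interior of $S'$. Let $t>\varepsilon$.

Take $X\in A_t$ and $Y\in\partial_\varepsilon\varphi(X)$. Let $X'$ minimize $w_-(X')-Y\cdot X'$ over $S'$. Then
$$(\varphi_0-w_-)(X')\ge(\varphi_0-w_-)(X)-\varepsilon.$$
So $X'\in A_{t-\varepsilon}$ is an interior point, and $Y\in\partial w_-(X')$. By (2.1),
$$|A_t|\le(1+\varepsilon)(1-\tau)^n|A_{t-\varepsilon}|.$$

Next take $X'\in F_t$ and $Y\in\partial w_+(X')$. On $\partial S'$, the convex function $\varphi_0(X)-Y\cdot X$ exceeds its value at $X'$ by at least $t$. The same then holds outside $S'$. Thus $Y\in\partial\varphi(S')\subset\mathcal A^*$ by (2.3), and every $X\in\partial_\varepsilon\psi(Y)$ lies in $S'$. Such an $X$ satisfies $(w_+-\varphi_0)(X)\ge t-\varepsilon$. Applying (2.1) to $F=\partial w_+(F_t)$ gives
$$(1+\tau)^n|F_t|\le(1+\varepsilon)|F_{t-\varepsilon}|.$$

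Iterating both inequalities $\lfloor\tau/\varepsilon\rfloor-1$ times gives
$$|A_\tau|+|F_\tau|\le Ce^{-c/\tau}.$$
So for small $\varepsilon$, every point of $S'$ is within distance $\tau^n$ of $S'\setminus(A_\tau\cup F_\tau)$. Both $w$ and $\varphi_0$ are bounded in $C^{1/n}(S')$. Hence $|\varphi_0-w|\le C\tau$ on $S'$.

**Step 3: Taylor expansion.** Since $\varphi\ge\varphi(0)$, we have $w\ge w(0)-C\tau$. By (1.1), $|Dw(0)|\le C\tau^{1/2}$. Let $Q(X)=\frac12X\cdot D^2w(0)X$. On a fixed ball about $0$,
$$|\varphi-Q|\le C(\tau+\tau^{1/2}|X|+|X|^3)\le C(\tau^{3/4}+Q^{3/2}).$$
Undoing the changes of variables proves the lemma. ∎

## 3. A local normal form

Put $\sigma=s-2\in(0,2]$ and $\nu=\min\{1+\sigma,2\}$, so that $\nu>1$ and $\nu\ge\sigma$. Fix a Hölder exponent $\alpha\le\min\{\sigma,1\}$ for $f$ and $g$.

To a contact pair $(x,y)$ attach the bounded *slopes* $p=G_x$ and $q=-G_y/G_z$. The inequality $D\ge0$ gives
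$$\begin{aligned}u(x')&\ge u(x)+p\cdot(x'-x)-C|x'-x|^2,\\ v(y')&\ge v(y)+q\cdot(y'-y)-C|y'-y|^2.\end{aligned}\tag{3.1}$$
For the second inequality, note that $v$ lies above the local solution $\zeta$ of $G(x,y',\zeta(y'))=u(x)$, because $G_z<0$. Taking suprema in (3.1), we see that $u+C|x|^2$ and $v+C|y|^2$ are restrictions of Lipschitz convex functions on $\mathbb R^n$.

Fix a contact pair $(\bar x,\bar y)$ with $\bar x\in\Omega$ and slopes $\bar p,\bar q$. By compactness, (G1) and (G1\*), contact pairs $(x_k,y_k)$ with slopes $p_k,q_k$ satisfy
$$(x_k,p_k)\to(\bar x,\bar p)\ \Rightarrow\ y_k\to\bar y,\qquad(y_k,q_k)\to(\bar y,\bar q)\ \Rightarrow\ x_k\to\bar x.\tag{3.2}$$
Apart from (3.1) and (3.2), Sections 3–5 use the smoothness and nondegeneracy of $G$ only near $(\bar x,\bar y,v(\bar y))$. This will matter on manifolds.

Let $B\subset\Omega$ and $B^*$ be the closed balls of a small radius $\rho$ about $\bar x$ and $\bar y$. Let $\rho'\ll\rho$. A *base pair* is a contact pair $(x_0,y_0)$ within distance $\rho'$ of $(\bar x,\bar y)$. Constants may depend on these local data. They never depend on the base pair, or on the parameters $\Lambda,h$ introduced below, unless indicated.

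Given a base pair, set
$$U=D(\cdot,y_0)\quad\text{on }B,\qquad V=D(x_0,\cdot)\quad\text{on }B^*\cap\overline{\Omega^*}.$$
These functions are nonnegative and vanish at $x_0$ and $y_0$ respectively.

**Lemma 3.1.** *For small $\rho$ there are uniformly bi-Lipschitz $C^{1+\sigma}$ coordinates $X$ on $B$ and $Y$ on $B^*$, vanishing at $x_0$ and $y_0$, such that*
$$|D-(U+V-X\cdot Y)|\le C(|X||Y|)^{1+\sigma/2}+C|X|V.\tag{3.3}$$
*In these coordinates the two densities are uniformly positive and $C^\alpha$, and they have the same value at the origin.*

*Proof.* Define $z(y)$ on $B^*$ by $G(x_0,y,z(y))=u(x_0)$, and put
$$b(x,y)=G(x,y,z(y))-G(x,y_0,v(y_0)).$$
Then $b$ vanishes when $x=x_0$ or $y=y_0$, and $b_{xy}(x_0,y_0)=E$. Also $v\ge z$, and
$$D(x,y)=U(x)-b(x,y)+\int_{z(y)}^{v(y)}|G_z(x,y,t)|\,dt.$$
The integral equals $V(y)$ when $x=x_0$. In general it is therefore $(1+O(|x-x_0|))V(y)$.

Set
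$$X=\lambda E^{-\top}b_y(x,y_0),\qquad Y=\lambda^{-1}b_x(x_0,y).$$
Here $\lambda$, bounded above and below, is chosen to make the densities agree at $0$. Since $DX(x_0)=\lambda\,\mathrm{Id}$ and $DY(y_0)=\lambda^{-1}E$, these are coordinates for small $\rho$.

The remainder $R=b-X\cdot Y$ has mixed derivative
$$R_{xy}=b_{xy}(x,y)-b_{xy}(x,y_0)E^{-1}b_{xy}(x_0,y),$$
which is bounded in $C^\sigma$. Both $R$ and $R_{xy}$ vanish when $x=x_0$ or $y=y_0$.

If $\sigma\le1$, it follows that $|R_{xy}|\le C\min\{|X|,|Y|\}^\sigma$. If $\sigma>1$, it follows that
$$|R_{xy}|\le C\min\{|X||Y|^{\sigma-1},\ |Y||X|^{\sigma-1}\}.$$
In both cases $|R_{xy}|\le C(|X||Y|)^{\sigma/2}$. Integrating once in each variable gives (3.3). ∎

We regard $U$ and $V$ as functions on $\mathsf X=X(B)$ and $\mathsf Y=Y(B^*\cap\overline{\Omega^*})$.

Call $x\in B$ a *wall point* if it has a partner outside $B^*$. Call $y\in B^*\cap\overline{\Omega^*}$ a *wall point* if it has a partner outside $B$ or lies on $\partial\Omega^*$. These notions do not depend on the base pair.

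**Lemma 3.2.** *If $\rho'$ is small, every wall point $x_1$ within $2\rho'$ of $\bar x$, with coordinate $X_1$, admits a vector $p$ such that*
$$c\le|p|\le C,\qquad U(X)\ge p\cdot(X-X_1)-C|X-X_1|^\nu\quad\text{on }\mathsf X.\tag{3.4}$$
*The same holds for $V$. For wall points on $\partial\Omega^*$ we assume here the exterior ball condition.*

*Proof.* By (3.2), the slope attached to a partner outside $B^*$ differs from $\bar p$ by a fixed amount. On the other hand, $G_x(x_1,y_0,v(y_0))$ is arbitrarily close to $\bar p$ when $\rho'$ is small. So (3.1) gives
$$U(x)\ge e\cdot(x-x_1)-C|x-x_1|^2,\qquad c\le|e|\le C.$$

Suppose $y_1$ has a partner outside $B$, with slope $q$. Taylor's formula, (3.1) and the Lipschitz continuity of $v$ give the same inequality for $V$, with
$$e=-(G_y+G_zq)(x_0,y_1,v(y_1)).$$
Again $|e|\ge c$ by (3.2).

If $y_1\in\partial\Omega^*$, an exterior ball gives a unit vector $e$ with $e\cdot(y-y_1)-C|y-y_1|^2\le0\le V(y)$.

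Passing to the coordinates $X$ or $Y$ changes the exponent $2$ to $\nu$. ∎

## 4. One scale

Let $\Lambda\ge1$ and $h>0$. We say that a base pair satisfies $\mathrm H(\Lambda,h)$ if the following statements hold, together with their analogues for $V$:

- **(a)** $|X|^2\le\Lambda(U(X)+h)$ on $\mathsf X$.
- **(b)** Every wall point $X_1$ with $U(X_1)\le h$ admits a vector $p$ satisfying (3.4) and $p\cdot X_1\ge1/\Lambda$.

Put $\delta=\delta(\Lambda,h)=(\Lambda^{1+2/\sigma}h)^{\alpha/2}$. If $\delta\le1$, then
$$\Lambda(\Lambda h)^{\sigma/2}\le\delta,\qquad(\Lambda h)^{1/2}\le(\Lambda h)^{\alpha/2}\le\delta,\qquad\Lambda^2h\le\delta.\tag{4.1}$$

**Lemma 4.1.** *There are $\delta_0,c_0,C_0>0$, with $C_0c_0^{1/2}\le\frac14$, such that the following holds. If $\mathrm H(\Lambda,h)$ holds and $\delta\le\delta_0$, there is a quadratic form $Q\ge c|X|^2/\Lambda$ with these properties:*

1. *The ellipsoid $\{Q\le c_0h\}$ lies in $\mathsf X$, contains $\{U\le c_0h/4\}$, and contains no wall point.*
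2. *On this ellipsoid, $|U-Q|\le C_0(\delta^{1/4}h+h^{-1/2}Q^{3/2})$.*

*The same holds for $V$, with another quadratic form.*

*Proof.* **Step 1: virtual points.** By (3.3), (a) and (4.1), and since $\frac12+\frac\sigma4\le1$,
$$|D-(U+V-X\cdot Y)|\le C\delta\,\frac{(h+U)(h+V)}h\quad\text{on }\mathsf X\times\mathsf Y.\tag{4.2}$$

Let $\mathcal P^*\subset\mathbb R^n\times[0,\infty)$ be the graph of $V$, together with one *virtual point* $(p,\,p\cdot X_1)$ for each wall point $X_1$ as in (b). Define $\mathcal P$ symmetrically, from the graph of $U$ and the wall points in $\mathsf Y$. Both sets are bounded, and virtual points have height at least $1/\Lambda$. We write their elements as $(X,U)\in\mathcal P$ and $(Y,V)\in\mathcal P^*$.

We claim that all such pairs satisfy
$$X\cdot Y\le U+V+C\delta\,\frac{(h+U)(h+V)}h.$$
For two graph points this is (4.2). For a graph point $(X,U)$ and a virtual point $(p,V)$ it follows from (3.4), because
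$$|X-X_1|^\nu\le C(\Lambda(U+h))^{\sigma/2}\le C\frac\delta\Lambda\cdot\frac{U+h}h\le C\delta V\,\frac{U+h}h.$$
The opposite case is symmetric. For two virtual points,
$$X\cdot Y\le C\le C\Lambda^2UV\le C\delta\,UV/h.$$

Now divide $X,Y$ by $\sqrt h$ and all heights by $h$, and enlarge $\delta$ by a constant factor. Then
$$X\cdot Y\le U+V+\delta(1+U)(1+V)\quad\text{on }\mathcal P\times\mathcal P^*.\tag{4.3}$$

For $X\in\mathsf X$ with $U(X)\le1$, call $(Y,V)\in\mathcal P^*$ a *mate* of $X$ if
$$X\cdot Y\ge U(X)+V-2\delta(1+V).\tag{4.4}$$
If $X$ is not a wall point, each of its partners is a mate, by (4.2). If $X$ is a wall point, its virtual point has $X\cdot Y=V\ge1/\delta$, so it is a mate. The symmetric statements hold for $Y\in\mathsf Y$ with $V(Y)\le1$.

**Step 2: an exact Legendre pair.** Put $\omega(t)=1+\delta(1+t)$ and
$$\varphi(\xi)=\sup_{(Y,V)\in\mathcal P^*}\frac{\xi\cdot Y-V}{\omega(V)},\qquad\psi=\varphi^*.$$
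Both functions are nonnegative and vanish at $0$. By (4.3), $X\cdot Y\le U\omega(V)+V\omega(U)+\delta$. Consequently
$$\varphi\Big(\frac X{\omega(U)}\Big)\le\frac U{\omega(U)}+\delta\ \text{ on }\mathcal P,\qquad\psi\Big(\frac Y{\omega(V)}\Big)\le\frac V{\omega(V)}+\delta\ \text{ on }\mathcal P^*.\tag{4.5}$$
The rest of the proof uses only (4.5) and Legendre duality, so it is symmetric in $\varphi$ and $\psi$. In particular, Young's inequality gives
$$\varphi(\xi)\ge\frac{\xi\cdot Y-V}{\omega(V)}-\delta\qquad\text{for }(Y,V)\in\mathcal P^*.\tag{4.6}$$

**Step 3: there are no walls.** Define $a,\mathcal A,\mathcal A^*$ as in Lemma 2.1. Suppose $X\in\mathcal A\cap\mathsf X$ and $U(X)\le1$, and let $(Y,V)$ be a mate of $X$. Use (4.6) at $\xi=(1+a)X$, together with (4.4):
$$U+aV-4\delta(1+V)\le(1+a)X\cdot Y-V\le(\tfrac12+\delta)\,\omega(V).$$
For small $\delta$ this gives
$$U\le\tfrac34,\qquad V\le2/a.\tag{4.7}$$
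Hence $X$ is not a wall point.

By (a), the corresponding point $x$ is within $C\sqrt{\Lambda h}$ of $x_0$, so it is not on $\partial B$. Thus $X$ is interior to $\mathsf X$. In the symmetric argument, the point is also not on $\partial\Omega^*$, since it is not a wall point.

The set $\{X\in\mathcal A\cap\mathsf X:U(X)\le1\}$ is therefore open and closed in the convex set $\mathcal A$. It contains $0$, so it equals $\mathcal A$. Thus $\mathcal A\subset\mathsf X$, the set $\mathcal A$ contains no wall point, and (4.7) holds throughout it. In particular, $\varphi$ has bounded sublevel sets. The same holds for $\mathcal A^*$ and $\psi$.

**Step 4: the mass inequalities.** Let $X\in\mathcal A$. By (4.4), (4.6) and (4.7), $\varphi(X)\ge U(X)-C\delta$. Conversely, $X$ is a convex combination of $X/\omega(U)$ and $(1+a)X$, with weight $O(\delta)$ on the latter. So (4.5) gives
$$|\varphi-U|\le C\delta\quad\text{on }\mathcal A.\tag{4.8}$$

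Put $\kappa=1/\omega(2/a)=1-O(\delta)$. If $Y$ is a partner of $X$, then $\psi(\kappa Y)\le V+\delta$, because $\psi$ is nondecreasing along rays from $0$. By (4.4) and (4.8),
$$\varphi(X)+\psi(\kappa Y)-X\cdot\kappa Y\le C\delta.$$
Thus, if $A\subset\mathcal A$ is compact and $A'$ is its set of partners, then $\kappa A'\subset\partial_{C\delta}\varphi(A)$.

Since $\gamma$ is concentrated on $\Gamma$, the source mass of $A$ is at most the target mass of $A'$. By (a), (4.1) and (4.7), the densities on these two sets are within a factor $1+C\delta$ of the same constant. Hence
$$|A|\le(1+C\delta)|\partial_{C\delta}\varphi(A)|.$$
The symmetric inequality holds on $\mathcal A^*$, which corresponds to a subset of $\Omega^*$.

**Step 5: conclusion.** Lemma 2.1 and (4.8) give $Q$ and assertion 2. Choose $c_0$ so that $\{Q\le c_0\}\subset\mathcal A$ and $C_0c_0^{1/2}\le\frac14$. On $\{Q=c_0/2\}$ we then have
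$$\varphi\ge\tfrac38c_0-C\delta^{1/4}>\tfrac14c_0+\delta.$$
If $U(X)\le c_0/4$, then (4.5) forces $Q(X/\omega(U))<c_0/2$, and so $Q(X)\le c_0$. This proves assertion 1.

Finally, return to the original scale. On $\{Q=c_0h\}$ we have $U\le h$, so $|X|^2\le2\Lambda h$ by (a). Hence $Q\ge c_0|X|^2/(2\Lambda)$. ∎

## 5. The radius of regularity

**Lemma 5.1.** *There are $\delta_1>0$ and $\beta\in(0,\alpha)$ such that the following holds. Suppose a base pair satisfies $\mathrm H(\Lambda,h)$ with $\delta(\Lambda,h)\le\delta_1$. Then $y_0\in\Omega^*$, and $x_0$ and $y_0$ are each other's only partners. Moreover, there is a positive definite quadratic form $Q_\infty\le C|X|^2/h$ such that*
$$|U(X)-Q_\infty(X)|\le C_h|X|^{2+\beta}\quad\text{on }\mathsf X.$$
*The constant $C_h$ depends on $h$ but not on the base pair.*

*Proof.* Put
$$h_k=2^{-k}h,\qquad\eta_k=2^{-\alpha k/24}\eta,\qquad t_k=\eta_k^2h_k.$$
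We choose a large constant $N$, then a small $\eta$, then $\delta_1$ so small that $\delta(N\Lambda,h_k)\le\eta_k^{12}\le\delta_0$ for all $k$. We prove by induction that $\mathrm H(N\Lambda,h_k)$ holds for all $k$. Part (b) is inherited from $\mathrm H(\Lambda,h)$.

Let $Q_0\ge c|X|^2/\Lambda$ be given by Lemma 4.1 at $(\Lambda,h)$. Suppose $Q_j$ has been obtained from that lemma at $(N\Lambda,h_j)$ for $1\le j\le k$. Then
$$|U-Q_j|\le C\eta_jt_j\quad\text{on }\{Q_j\le t_j\}.\tag{5.1}$$
Compare consecutive estimates on the set $\{\max(Q_j,Q_{j+1})=t_{j+1}\}$. Since $t_j\le4t_{j+1}$, homogeneity gives
$$|Q_{j+1}-Q_j|\le C\eta_j\max(Q_j,Q_{j+1}).\tag{5.2}$$
For small $\eta$ it follows that $\frac12Q_0\le Q_j\le2Q_0$ for $j\le k$.

Let $X\in\mathsf X$. If $U(X)>c_0h/4$, the initial hypothesis gives $|X|^2\le C\Lambda U(X)$. Otherwise let $j\le k$ be the largest index with $U(X)\le c_0h_j/4$. Then $Q_j(X)\le c_0h_j$, so
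$$|X|^2\le C\Lambda h_j\le C'\Lambda\,(U(X)+h_{k+1}).$$
These constants do not depend on $N$, and the same argument applies to $V$. A large choice of $N$ therefore closes the induction.

Letting $k\to\infty$ gives $U\ge|X|^2/(N\Lambda)$ and $V\ge|Y|^2/(N\Lambda)$. By Lemma 4.1, neither $x_0$ nor $y_0$ is a wall point. This proves the first assertion.

By (5.2), $Q_k$ converges to some $Q_\infty$, with $|Q_k-Q_\infty|\le C\eta_kQ_\infty$. By (5.1),
$$|U-Q_\infty|\le C\eta_kt_k\quad\text{on }\{Q_\infty\le t_k/2\}.$$
Here $\eta_k\le C(t_k/h)^{\beta/2}$ with $\beta=\alpha/(12+\alpha)$. Finally, $U$ is Lipschitz, so $\{|X|\le ch\}\subset\{Q_0\le c_0h\}$. This gives $Q_\infty\le C|X|^2/h$, and the stated expansion follows. ∎

Call a contact pair $(x_0,y_0)$ *$\Lambda$-good* if $B_{1/\Lambda}(y_0)\subset\Omega^*$ and, for some vectors $p,q$,
$$\begin{aligned}u(x)&\le u(x_0)+p\cdot(x-x_0)+\Lambda|x-x_0|^2&&\text{on }B,\\ v(y)&\le v(y_0)+q\cdot(y-y_0)+\Lambda|y-y_0|^2&&\text{on }B^*\cap\overline{\Omega^*}.\end{aligned}$$

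**Proposition 5.2.** *Let $\Lambda\ge1$, and let $(x_0,y_0)$ be a $\Lambda$-good pair within $\rho'/2$ of $(\bar x,\bar y)$. Then every point within distance $c\,\Lambda^{-1-1/\sigma}$ of $x_0$ is regular.*

*Proof.* **Step 1: the condition H at $(x_0,y_0)$.** The functions $G(\cdot,y_0,v(y_0))$ and $z$ touch $u$ and $v$ from below at interior points. Their gradients there are therefore $p$ and $q$. Hence
$$U\le C\Lambda|X|^2,\qquad V\le C\Lambda|Y|^2.\tag{5.3}$$
Both $\mathsf X$ and $\mathsf Y$ contain the ball of radius $c/\Lambda$ about $0$.

Given $Y\in\mathsf Y$, use $D\ge0$ and (3.3) at $X=tY/\Lambda$, where $t$ is a small constant:
$$t\frac{|Y|^2}\Lambda\le C(t^2+t^{1+\sigma/2})\frac{|Y|^2}\Lambda+CV(Y).$$
This and the symmetric argument give
$$|X|^2\le C\Lambda U,\qquad|Y|^2\le C\Lambda V.\tag{5.4}$$

Let $h=\theta\Lambda^{-1-2/\sigma}$, where $\theta$ is a small constant to be chosen. By (5.4), a wall point with $U(X_1)\le h$ satisfies $|X_1|\le C\theta^{1/2}\Lambda^{-1/\sigma}$. So Lemma 3.2 provides a vector $p$ for it. Evaluate (3.4) at $X=tp/\Lambda$ and use (5.3):
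$$p\cdot X_1\ge\frac{ct-Ct^\nu-C\theta^{\sigma/2}}\Lambda\ge\frac{c'}\Lambda.$$
Here $t$ is fixed small, and $\theta$ is sufficiently small.

The same argument applies to $V$. When $\sigma\le1$, a point with $V(Y_1)\le h$ has $|Y_1|\le C\theta^{1/2}/\Lambda$, so it is not on $\partial\Omega^*$. No exterior ball is needed in that case.

Thus $\mathrm H(C\Lambda,h)$ holds, with $\delta\le C\theta^{\alpha/2}$.

**Step 2: the condition H at nearby pairs.** Let $(x_1,y_1)$ be any contact pair with
$$|x_1-x_0|\le\theta\sqrt{h/\Lambda}=\theta^{3/2}\Lambda^{-1-1/\sigma}.\tag{5.5}$$
Keep the coordinates and the functions $U,V$ of the pair $(x_0,y_0)$, and rescale so that $h=1$. Write $o(1)$ for quantities that tend to $0$ with $\theta$, uniformly in $\Lambda$ and in the points involved.

By (5.3), $U(X_1)$ and $U(2X_1)$ are $o(1)$. By Lemma 4.1, $x_1$ is not a wall point, so $y_1\in B^*$. Apply (4.2) at $(X_1,Y_1)$ and at $(2X_1,Y_1)$. With $V_1=V(Y_1)$,
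$$X_1\cdot Y_1\ge V_1-o(1)(1+V_1),\qquad2X_1\cdot Y_1\le V_1+o(1)(1+V_1).$$
Hence $V_1=o(1)$. Lemma 4.1 for $V$ now shows that $2Y_1\in\mathsf Y$ and $V(2Y_1)=o(1)$.

Next, (4.2) at $(X,2Y_1)$ gives $2X\cdot Y_1\le U+o(1)(1+U)$ on $\mathsf X$. Insert this in (4.2) at $(X,Y_1)$, and argue symmetrically with $2X_1$. In the original scale we obtain
$$D(x,y_1)\ge\tfrac13U(x)-o(1)h,\qquad D(x_1,y)\ge\tfrac13V(y)-o(1)h.\tag{5.6}$$

By (5.4), $(x_1,y_1)$ is a base pair when $\theta$ is small. Put $h'=c_0h/16$. By (5.6) and Lemma 4.1, the sets $\{D(\cdot,y_1)\le h'\}$ and $\{D(x_1,\cdot)\le h'\}$ contain no wall points. By (5.4) and (5.6),
$$|x-x_1|^2\le C\Lambda(D(x,y_1)+h'),\qquad|y-y_1|^2\le C\Lambda(D(x_1,y)+h').$$
So $(x_1,y_1)$ satisfies $\mathrm H(C\Lambda,h')$, with $\delta=o(1)$. Fix $\theta$ so that Lemma 5.1 applies.

**Step 3: regularity.** At every point $x_1$ of the ball (5.5), Lemma 5.1 gives a second-order Taylor expansion of $u$. Its remainder is $O(|x-x_1|^{2+\beta})$, uniformly in $x_1$. Hence $u$ is locally $C^{2,\beta}$ in the open ball.

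The same lemma shows that the partner $T(x)$ is unique, lies in $\Omega^*$, and has no other partner. It also shows that $D^2u-G_{xx}>0$. Since $\Gamma$ is compact, $T$ is continuous.

The pair $(y,z)=(T(x),v(T(x)))$ solves
$$G_x(x,y,z)=Du(x),\qquad G(x,y,z)=u(x).$$
By (G2) and the implicit function theorem, $T$ is $C^1$. Differentiating gives $E\,DT=D^2u-G_{xx}$. So $T$ is a diffeomorphism onto its image. ∎

## 6. Proofs of Theorems 1 and 2

Let $w$ be convex and let $\ell$ be a supporting affine function at $x$. The function $w-\ell$ is nonnegative and subharmonic, and it vanishes at $x$. The mean value inequality and the formula for spherical means give
$$\sup_{B_r(x)}(w-\ell)\le C\int_0^{2r}t^{1-n}\,\Delta w(B_t(x))\,dt.\tag{6.1}$$

**Proof of Theorem 1.** Cover the compact set $\Gamma\cap(K\times\overline{\Omega^*})$ by finitely many of the $\rho'/2$-neighbourhoods in Proposition 5.2.

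Apply (6.1) to the convex extensions of $u+C|x|^2$ and $v+C|y|^2$. Their Laplacians are locally finite measures. The right side of (6.1) is at most $Cr^2$ times the local maximal function of $\Delta w$ at $x$. By the weak $(1,1)$ maximal inequality, the two upper paraboloids in the definition of a good pair exist outside sets of Lebesgue measure $C/\Lambda$.

Also, the $1/\Lambda$-neighbourhood of $\partial\Omega^*$ has measure at most $C/\Lambda$. The marginals of $\gamma$ have bounded densities. So in each of the finitely many neighbourhoods, the pairs that are not $\Lambda$-good have $\gamma$-measure at most $C/\Lambda$.

By Proposition 5.2, no pair $(x,y)$ with $\operatorname{dist}(x,\Sigma)<c\Lambda^{-1-1/\sigma}$ is $\Lambda$-good. Since $f$ is bounded below,
$$\big|\{x\in K:\operatorname{dist}(x,\Sigma)<c\Lambda^{-1-1/\sigma}\}\big|\le C/\Lambda\qquad(\Lambda\ge1).$$
This is the stated estimate, because $\frac\sigma{1+\sigma}=\frac{s-2}{s-1}$.

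Applied to a slightly larger compact set, it shows that for small $r$ the set $\Sigma\cap K$ is covered by $Cr^{-(n-1+1/(s-1))}$ balls of radius $r$. The Hausdorff measure bound follows. ∎

**Proof of Theorem 2.** Take $G=-d^2/2-z$. Kantorovich duality gives $(u,v,\gamma)$, and $\gamma$ is induced by the optimal map [Mc].

For a contact pair $(x,y)$, choose a minimizing geodesic between $x$ and $y$, parametrized on $[0,1]$. Let $p$ and $q$ be its initial velocities from $x$ and from $y$, regarded as covectors. The uniform semiconcavity of $d^2$ [V, Chapter 10] gives (3.1) in charts. Property (3.2) holds because $y=\exp_xp$ and $x=\exp_yq$.

Let $\mathcal C$ be the closed set of points $x$ that have a partner in the cut locus of $x$. If $(\bar x,\bar y)\in\Gamma$ and $\bar x\notin\mathcal C$, then $G$ is smooth near this pair and satisfies (G2). So Sections 3–5 and the proof of Theorem 1 apply in charts, with $\sigma=2$. Hence $\Sigma$ has locally finite $\mathcal H^{n-2/3}$ measure in $M\setminus\mathcal C$.

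It remains to estimate $\mathcal C$. Work in a chart in which $w=u+C|x|^2$ is convex. We claim that each $x\in\mathcal C$ has a supporting affine function $\ell$ and a constant $c_x>0$ with
$$\sup_{B_r(x)}(w-\ell)\ge c_xr^{4/3}\quad\text{for small }r.\tag{6.2}$$

Let $y$ be a partner of $x$ in its cut locus. If two minimizing geodesics join $x$ to $y$, then $w$ has two subgradients at $x$, and (6.2) is clear.

Otherwise $y=\exp_xp$ is conjugate to $x$ along the minimizing geodesic. Choose $\xi\ne0$ in the kernel of $d(\exp_x)_p$, and set
$$z_t=\exp_x\big(\tfrac12(p+t\xi)\big),\qquad y_t=\exp_x(p+t\xi).$$
Then $d(y_t,y)=O(t^2)$. The function
$$F(z)=d^2(x,z)+d^2(z,y)-\tfrac12d^2(x,y)$$
is nonnegative, is smooth near $z_0$, and vanishes at $z_0$.

The point $z_t$ is critical for $d^2(x,\cdot)+d^2(\cdot,y_t)$. Hence $\nabla F(z_t)=O(t^2)$, and so $F(z_t)=O(|t|^3)$. Since $t\mapsto F(z_t)$ is smooth and nonnegative, in fact $F(z_t)=O(t^4)$. For $x'$ near $x$,
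$$\begin{aligned}u(x')&\ge-v(y)-d^2(x',z_t)-d^2(z_t,y)\\&=u(x)-F(z_t)-\big[d^2(x',z_t)-d^2(x,z_t)\big]\\&\ge u(x)+(p+t\xi)\cdot(x'-x)-C|x'-x|^2-Ct^4.\end{aligned}$$
Take $x'-x$ of length $r$ in the direction of the covector $\xi$, and take $t=\kappa r^{1/3}$ with $\kappa$ small. This proves (6.2).

By (6.1) and (6.2), every $x\in\mathcal C$ satisfies
$$\limsup_{t\to0}\,t^{-(n-2/3)}\,\Delta w(B_t(x))>0.$$
By the Vitali covering lemma, the set where this upper density exceeds $1/j$ has locally finite $\mathcal H^{n-2/3}$ measure. Taking the union over $j$ completes the proof. ∎

## 7. Sharpness: proof of Theorem 3

We construct the solution in partial Legendre variables $(\xi,t)=(x_1,y_2)$. In these variables the transport plan has a density $m\ge0$, and singularities occur where $m$ vanishes. We first take $n=2$.

**A Cantor set.** Let $r_k=4^{-k^2}$ and $Z_0=[0,1]$. Divide each component of $Z_k$ into closed intervals of length $r_k$, called *$k$-cells*. Let $Z_{k+1}$ be the union of their closed middle quarters. The division is possible because $r_k/4=4^{2k}r_{k+1}$. There are $4^{-k}/r_k$ cells of order $k$. Put $Z=\bigcap_kZ_k$.

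**The density $m$.** Choose an even $\chi\in C_c^\infty(-\frac12,\frac12)$ with
$$|\chi|\le1,\qquad\int\chi=0,\qquad\chi=1\text{ on }[-\tfrac15,\tfrac15].$$
Put $\tilde\chi(t)=\chi(20(t-\frac16))$, which is supported in $(\frac18,\frac15)$. Both functions have vanishing moments of orders $0$ and $1$. So $\chi=P''$ and $\tilde\chi=\tilde P''$ for some $P,\tilde P\in C_c^\infty(-\frac12,\frac12)$.

Summing over the $k$-cells $J$, with centres $t_J$, define
$$P_k(t)=r_k^2\sum_JP\Big(\frac{t-t_J}{r_k}\Big),\qquad\chi_k=P_k''.$$
Define $\tilde P_k$ and $\tilde\chi_k$ likewise. Let $\mu_k=2^{-k}r_k^{s-2}$ if $s<\infty$, and $\mu_k=4^{-k^3}$ if $s=\infty$. In both cases $\mu_0=1$ and $\mu_k\downarrow0$. Set
$$A(\xi,t)=\frac{t^2}2-\sum_{k\ge0}\Big[(\mu_k-\mu_{k+1})\chi_k(\xi)P_k(t)+\mu_{k+1}\tilde\chi_k(\xi)\tilde P_k(t)\Big].$$
For each finite $s'$, the $k$-th term has $C^{s'}$ norm $O(\mu_kr_k^{2-s'})$. Hence $A\in C^s$.

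Let $A'$ denote the derivative of $A$ in its second variable. The function $m=A''$ is symmetric in $(\xi,t)$, since
$$m=\sum_k(\mu_k-\mu_{k+1})\big(1-\chi_k(\xi)\chi_k(t)\big)-\sum_k\mu_{k+1}\tilde\chi_k(\xi)\tilde\chi_k(t).$$
The first sum is nonnegative.

Suppose $\tilde\chi_k(\xi)\tilde\chi_k(t)\ne0$. Then $\xi,t\in Z_k\setminus Z_{k+1}$. At both points, $\chi_j=1$ for $j\le k$, $\chi_j=0$ for $j>k$, and $\tilde\chi_j=0$ for $j\ne k$. So there
$$m=\mu_{k+1}\big(1-\tilde\chi_k(\xi)\tilde\chi_k(t)\big).$$
Thus $m\ge0$ everywhere, and $m$ vanishes on a small open square inside every product of two $k$-cells.

**The transport problem.** Define
$$\Theta(\xi,t)=\tfrac12(\xi^2+t^2)-A(\xi,t)-A(t,\xi)\ \in C^s_c((0,1)^2).$$
Up to functions of $x$ alone and of $y$ alone, the cost is $-b$, where $b=x\cdot y+\Theta(x_1,y_2)$. The maps $y\mapsto b_x$ and $x\mapsto b_y$ are shears. They are therefore diffeomorphisms of $\mathbb R^2$ with Jacobian $1$.

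On $[0,1]^2$ put
$$u(x)=\frac{x_1^2}2+\max_{0\le t\le1}\big[x_2t-A(x_1,t)\big],\qquad v(y)=\frac{y_2^2}2+\max_{0\le\xi\le1}\big[y_1\xi-A(y_2,\xi)\big].$$
Taking $t=y_2$ and $\xi=x_1$ shows that $u(x)+v(y)\ge b(x,y)$. Since $A$ is convex in its second variable, equality holds at
$$x=\Phi(\xi,t):=(\xi,A'(\xi,t)),\qquad y=\Psi(\xi,t):=(A'(t,\xi),t).$$

The function $A'(\xi,\cdot)$ is nondecreasing from $[0,1]$ onto $[0,1]$, with derivative $m$. Since $m$ is symmetric, both $\Phi$ and $\Psi$ push $m\,d\xi\,dt$ forward to Lebesgue measure. Hence $\gamma=(\Phi,\Psi)_\#(m\,d\xi\,dt)$ is optimal. By the twist condition it is the unique optimal plan, and it is induced by a map $T$ with $T_2=\partial_2u$ almost everywhere.

**The singular set.** If $m$ vanishes near $(\xi,t)$, then $u(\xi,\cdot)$ has a corner at $A'(\xi,t)$. So $\partial_2u$ has no continuous representative near $\Phi(\xi,t)$, that is, $\Phi(\xi,t)\in\Sigma_0$. Such points $(\xi,t)$ accumulate at every point of $Z\times Z$, and $\Sigma_0$ is relatively closed. Therefore
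$$\Sigma_0\supset\Phi(Z\times Z)=Z\times F(Z),\qquad F(t)=t-\sum_k(\mu_k-\mu_{k+1})P_k'(t).$$
Here we used that $\chi_k=1$ and $\tilde\chi_k=0$ on $Z$.

The function $F$ is nondecreasing. On a $k$-cell $J$ we have $\chi_j=1$ for $j<k$, while $\chi_j$ has mean zero for $j\ge k$. Hence $|F(J)|=\mu_kr_k$.

Let $\pi$ be the probability measure on $Z$ that gives mass $4^{k-k^2}$ to each $k$-cell. An interval of length at most $r_k$ meets at most three $k$-cells. An interval of length at most $\mu_kr_k$ meets at most three of their images under $F$. So a square of side $\ell=4^{-j}$ has $(\pi\otimes F_\#\pi)$-measure at most
$$9\cdot4^{k-k^2}\,4^{k'-k'^2},$$
where $k$ and $k'$ are the largest integers with $r_k\ge\ell$ and $\mu_{k'}r_{k'}\ge\ell$. Here $k=\sqrt j+O(1)$.

- If $s<\infty$, then $k'=\sqrt{j/(s-1)}+O(1)$. The measure of the square is at most $\ell^{\,1+\frac1{s-1}}\,4^{O(\sqrt j)}$. The mass distribution principle gives $\dim_{\mathcal H}\Sigma_0\ge1+\frac1{s-1}$.

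- If $s=\infty$, then $k'=j^{1/3}+O(1)$. The measure of the square is at most $\ell\,4^{-j^{2/3}+O(\sqrt j)}=o(\ell)$. So $\pi\otimes F_\#\pi$ vanishes on every set of $\sigma$-finite $\mathcal H^1$ measure, while it gives full mass to $\Sigma_0$.

For $n>2$, add $\frac12\sum_{i\ge3}x_i^2$ to $u$ and $\frac12\sum_{i\ge3}y_i^2$ to $v$, and transport the remaining variables by the identity. Taking the product of the measure above with Lebesgue measure on $(0,1)^{n-2}$ proves both assertions. ∎
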